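\documentclass[11pt,oneside]{article}
\usepackage{geometry,amssymb,amsmath,amsthm}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\title{The best constant in orthonormal Strichartz estimates\\ for free and repulsive Hamiltonians in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
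We determine the best constant in the orthonormal Strichartz estimate of Frank--Lewin--Lieb--Seiringer and Frank--Sabin, in every dimension and for all nontrivial exponents. It is given explicitly by Gamma functions, it coincides with the semiclassical constant, and it is not attained. The same constant is optimal for the repulsive Hamiltonian, for the Stark Hamiltonian and, up to the first conjugate time, for every quadratic potential. We first prove a sharp one-dimensional estimate by means of an obstacle problem for the half Laplacian. A trace inequality for monotone families of matrices then extends this estimate to operator-valued potentials without changing the constant, which allows an induction on the dimension.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $H$ be a self-adjoint operator on $L^2(\R^d)$. The Strichartz estimates
\begin{align}
\|e^{-itH}f\|_{L^q_tL^r_x}\lesssim\|f\|_2 \label{eq:single}
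\end{align}
measure the dispersion of one quantum particle. For $H=-\Delta$ they hold for all $\frac d2$-admissible pairs (see Notations below); we refer to \cite{St} and \cite{KT}. Their counterpart for many fermions is the orthonormal Strichartz estimate
\begin{align}
\left\|\sum_j\nu_j|e^{-itH}f_j|^2\right\|_{L^{q/2}(I;L^{r/2}_x)}\le C\|\nu\|_{\ell^\beta},\qquad \beta=\frac{2r}{r+2}, \label{eq:ons}
\end{align}
where $\{f_j\}$ is orthonormal in $L^2(\R^d)$ and $I$ is an interval. For $H=-\Delta$ and $I=\R$ it was proved in \cite{FLLS} for $r\le 2+\frac4d$ and in \cite{FS} for $r<\frac{2(d+1)}{d-1}$. Neither $\beta$ nor, with this $\beta$, the range of $r$ can be enlarged \cite{FLLS}. Hoshiya \cite{H} derived \eqref{eq:ons} from a dispersive estimate for a general unitary group. His applications include the repulsive Hamiltonian $-\Delta-x^2$, the Stark Hamiltonian and unbounded electromagnetic potentials. For data with regularity see \cite{BHLNS}, and for the recent solution of the endpoint problems see \cite{HT} and \cite{GHT}.

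These works concern the exponents. The present paper concerns the constant. The estimate \eqref{eq:ons} was introduced as a time-dependent analogue of the Lieb--Thirring inequality \cite{LT}, for which the best constant is a central problem. As in that problem there are two natural lower bounds for $C$. One is the one-particle constant coming from \eqref{eq:single}. The other is the semiclassical constant coming from the kinetic transport equation. Frank \cite[Section 3.1, remark (f) after Theorem 8]{Fr} raised the question of their role, in analogy with the Lieb--Thirring conjecture. Our main result is that the best constant in \eqref{eq:ons} is always the semiclassical one. For $\alpha>d+1$ we set
\begin{align}
K_{d,\alpha}:=\frac1{4^d}\,\frac{\Gamma\left(\frac{\alpha-d-1}2\right)\Gamma\left(\frac\alpha2\right)}{\Gamma\left(\frac{\alpha-d}2\right)\Gamma\left(\frac{\alpha-1}2\right)}. \label{eq:K}
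\end{align}

\begin{thm}\label{thm:main}
Let $d\ge1$ and $H=-\Delta+W$, where $W$ is a real polynomial of degree at most two. Let $\kappa$ be the largest eigenvalue of $\frac12\nabla^2W$. Let $I$ be a nonempty open interval, which is arbitrary if $\kappa\le0$ and has length at most $\frac{\pi}{2\sqrt\kappa}$ if $\kappa>0$. Suppose that $(q,r)$ is $\frac d2$-admissible and
\[
2<r<\frac{2(d+1)}{d-1},\qquad \beta=\frac{2r}{r+2},\qquad \alpha=\beta'=\frac{2r}{r-2}.
\]
Then
\begin{align}
\left\|\sum_j\nu_j|e^{-itH}f_j|^2\right\|_{L^{q/2}(I;L^{r/2}_x)}<K_{d,\alpha}^{1/\alpha}\,\|\nu\|_{\ell^\beta} \label{eq:main}
\end{align}
for every orthonormal system $\{f_j\}$ in $L^2(\R^d)$ and every nonzero $\nu\in\ell^\beta$. The constant $K_{d,\alpha}^{1/\alpha}$ cannot be replaced by a smaller one.
\end{thm}

In particular we may take $I=\R$ for $-\Delta$, $-\Delta-x^2$ and $-\Delta-x_1$. The condition on $r$ is equivalent to $d+1<\alpha<\infty$, and $K_{d,\alpha}$ has a simple pole at $\alpha=d+1$. For $r=2$ the best constant is trivially $1$. The next corollary identifies $K_{d,\alpha}^{1/\alpha}$ as the semiclassical constant.

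\begin{corollary}\label{cor:kinetic}
For the exponents in Theorem \ref{thm:main}, the best constant in
\[
\left\|\int_{\R^d}F(x-2t\xi,\xi)\frac{d\xi}{(2\pi)^d}\right\|_{L^{q/2}_tL^{r/2}_x}\le C\left(\iint_{\R^{2d}}|F|^\beta\,\frac{dxd\xi}{(2\pi)^d}\right)^{1/\beta}
\]
is $C=K_{d,\alpha}^{1/\alpha}$.
\end{corollary}

When $q=r$, this classical inequality is a form of the endpoint X-ray transform inequality. Its sharp version is due to Christ \cite{Ch} for $d=1$ and to Drouot \cite{Dro} in general.

\begin{remark}
For $q=r=2+\frac4d$ we have $\alpha=d+2$ and
\[
K_{d,d+2}=\frac{\sqrt\pi\,\Gamma(\frac d2+1)}{4^d\,\Gamma(\frac{d+1}2)}.
\]
Thus the best constants for $d=1,2,3$ are $(\frac\pi8)^{1/3}$, $8^{-1/4}$ and $(\frac{3\pi}{256})^{1/5}$. The one-particle constants for $-\Delta$ and $d=1,2$ are $12^{-1/6}$ and $\frac12$ (\cite{Fo}, \cite{HZ}). Since \eqref{eq:single} has a maximizer for $-\Delta$ \cite{Sh}, Theorem \ref{thm:main} shows that the one-particle constant is strictly smaller than $K_{d,\alpha}^{1/\alpha}$ for all $d$ and $r$ under consideration.
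\end{remark}

We deduce the upper bound from a criterion which does not mention a Hamiltonian. Let $\{U(t)\}_{t\in I}$ be a strongly continuous family of unitary operators on $L^2(\R)$. For a finite rank operator $G=\sum_n\langle\cdot,g_n\rangle f_n$ we write $\rho_G(t)=\sum_nU(t)f_n\,\overline{U(t)g_n}$. We say that $U$ satisfies condition \eqref{eq:S} if
\begin{align}
\int_I\big\||D|^{1/2}\rho_G(t)\big\|_2^2\,dt\le\frac12\|G\|_{\fS^2}^2\quad\text{for all finite rank }G. \tag{S}\label{eq:S}
\end{align}
For the free propagator and $I=\R$ equality holds. This is the operator form of the Ozawa--Tsutsumi identity \cite{OT}.

\begin{thm}\label{thm:abstract}
Suppose that $U_1,\dots,U_d$ satisfy \eqref{eq:S} on $I$, and let $U(t)=U_1(t)\otimes\cdots\otimes U_d(t)$. Let $\alpha>d+1$ and $0\le V\in Z_{d,\alpha}:=L^{\frac\alpha{\alpha-d}}(I;L^{\frac\alpha2}(\R^d))$. Then the quadratic form of
\[
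A_V:=\int_IU(t)^*V(t,\cdot)U(t)\,dt
\]
defines an operator in $\fS^\alpha$, and
\begin{align}
\tr A_V^\alpha\le K_{d,\alpha}\|V\|_{Z_{d,\alpha}}^\alpha. \label{eq:dual}
\end{align}
\end{thm}

We follow the strategy which Laptev and Weidl \cite{LW} used for Lieb--Thirring inequalities: prove a one-dimensional estimate for operator-valued potentials, and then remove one variable at a time. Their one-dimensional estimate comes from trace formulas of scattering theory. Ours has two ingredients. First, condition \eqref{eq:S} bounds $\tr(A_V-\lambda)_+^2$ by the energy of an obstacle problem for $|D|$, and a suitable integral of this energy over $\lambda$ can be estimated sharply. Second, in the operator-valued case the threshold $\lambda$ must be replaced by an operator which does not commute with $A_V$. Lemma \ref{lem:matrix} shows that this costs nothing, because of a monotonicity property of the obstacle problem.

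Integration over thresholds goes back to Aizenman and Lieb \cite{AL}. The phase space Plancherel identity behind \eqref{eq:S} was applied to orthonormal Strichartz estimates in \cite{BBGNO}. The value of our constant comes from the sharp reversed Hardy--Littlewood--Sobolev inequality of Dou and Zhu \cite{DZ}. The lower bound uses coherent states, as does the proof of the optimality of $\beta$ in \cite{FLLS}.

\begin{remark}
Two related questions are not settled here. If only $\nu_j\in\{0,1\}$ is allowed, as in the statement of \cite[Theorem 8]{Fr}, then \eqref{eq:main} gives an explicit bound, but the best constant for that subclass may be smaller. We also do not determine the best constant when only a dispersive estimate is assumed, as in \cite{H} and \cite{HT}.
\end{remark}

Section \ref{sec:obstacle} treats the obstacle problem. Section \ref{sec:trace} contains the proof of Theorem \ref{thm:abstract}. In Section \ref{sec:quadratic} we prove Theorem \ref{thm:main} and Corollary \ref{cor:kinetic} and give further examples.

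\subsubsection*{\textbf{Notations}}
\begin{itemize}
\item A pair $(q,r)\in[2,\infty]^2$ is $\frac d2$-admissible if $\frac2q+\frac dr=\frac d2$ and $(d,q,r)\ne(2,2,\infty)$. For the exponents of Theorem \ref{thm:main}, $Z_{d,\alpha}$ is the dual of $L^{q/2}(I;L^{r/2}_x)$.

\item We write $D=-i\partial_x$, $\hat u(\xi)=\int e^{-ix\xi}u(x)dx$ and $a_\pm=\max\{\pm a,0\}$. Inner products are linear in the first variable.

\item $\fS^p$ is the Schatten class. For a bounded operator $T\ge0$ and $p\ge1$,
\begin{align}
\tr T^p=\sup\sum_j\langle Tf_j,f_j\rangle^p\in[0,\infty], \label{eq:variational}
\end{align}
where the supremum is over finite orthonormal systems.

\item On the line we use the form
\[
\cD(u,\varphi)=\frac1{2\pi}\int|\xi|\hat u\,\overline{\hat\varphi}\,d\xi=\frac1{2\pi}\iint\frac{(u(x)-u(y))\overline{(\varphi(x)-\varphi(y))}}{|x-y|^2}dxdy,
\]
and $\cD(u)=\cD(u,u)=\||D|^{1/2}u\|_2^2$. We set $\cC=\{u\in L^1(\R)\mid u\ge0,\ \cD(u)<\infty\}$. The quantity $\|u\|_1+\cD(u)^{1/2}$ controls the norms of $H^{1/2}$ and of $L^p$, $1\le p<\infty$.

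\item For $\mu>-1$ and $\alpha>2$,
\[
m_\mu=\frac1\pi\int_0^\pi\sin^\mu\theta\,d\theta=\frac{\Gamma(\frac{\mu+1}2)}{\sqrt\pi\,\Gamma(\frac\mu2+1)},\qquad k_\alpha=\frac{m_{\alpha-3}}{4m_{\alpha-2}},\qquad c_\alpha=\frac{\alpha(\alpha-1)(\alpha-2)}2.
\]
Then $K_{1,\alpha}=k_\alpha$, $K_{d,\alpha}=k_\alpha K_{d-1,\alpha-1}$ and
\begin{align}
a^\alpha=c_\alpha\int_0^\infty\lambda^{\alpha-3}(a-\lambda)_+^2\,d\lambda\qquad(a\ge0). \label{eq:layer}
\end{align}
\end{itemize}

\section{An obstacle problem for the half Laplacian}\label{sec:obstacle}
Throughout this section $\alpha>2$ and $0\le v\in L^{\alpha/2}(\R)$. For $\lambda>0$ we define
\[
J_{v,\lambda}(u)=2\int_\R(v-\lambda)u\,dx-\cD(u),\qquad \cE_v(\lambda)=\sup_{u\in\cC}J_{v,\lambda}(u).
\]
The function $\cE_v$ is nonnegative and nonincreasing.

\subsection{\textbf{Sharp bound for the energy}}
We use the sharp reversed Hardy--Littlewood--Sobolev inequality on the circle (\cite[Theorem 1.2]{DZ}, see also \cite{NN}). It says that, for $\mu>0$, constants minimize
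\[
\|g\|_{2/(2+\mu)}^{-2}\iint_{\mathbb S^1\times\mathbb S^1} g(\omega)|\omega-\omega'|^\mu g(\omega')\,d\omega d\omega'
\]
among nonzero $g\ge0$ in $L^{2/(2+\mu)}(\mathbb S^1)$. With $\omega=e^{2i\theta}$, $\mu=\alpha-2$ and $g=F^{\alpha/2}$, it reads
\begin{align}
m_{\alpha-2}\left(\frac1\pi\int_0^\pi F\,d\theta\right)^\alpha\le\frac1{\pi^2}\int_0^\pi\!\!\int_0^\pi F(\theta)^{\frac\alpha2}F(\theta')^{\frac\alpha2}|\sin(\theta-\theta')|^{\alpha-2}d\theta d\theta' \label{eq:rhls}
\end{align}
for measurable $F\ge0$. We combine it with a change of variables of the kind used by Drury \cite{Dru}.

\begin{lemma}\label{lem:average}
Let $v$ be even and $\bar v(s)=\frac1\pi\int_0^\pi v(s\cos\theta)d\theta$. Then
\[
\int_{\R^2}\bar v(|z|)^\alpha dz\le4k_\alpha\|v\|_{\alpha/2}^\alpha.
\]
\end{lemma}
\begin{proof}
Put $e_\theta=(\cos\theta,\sin\theta)$. The function $F(\theta)=v(z\cdot e_\theta)$ is $\pi$-periodic with mean $\bar v(|z|)$. We apply \eqref{eq:rhls} and integrate over $z\in\R^2$. The map $z\mapsto(z\cdot e_\theta,z\cdot e_{\theta'})$ has Jacobian $|\sin(\theta-\theta')|$. Hence the right hand side becomes $m_{\alpha-3}(\int v^{\alpha/2})^2$.
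\end{proof}

\begin{proposition}\label{prop:energy}
We have
\begin{align}
c_\alpha\int_0^\infty\lambda^{\alpha-3}\cE_v(\lambda)\,d\lambda\le2k_\alpha\|v\|_{\alpha/2}^\alpha. \label{eq:energy}
\end{align}
In particular $\cE_v(\lambda)$ is finite and tends to $0$ as $\lambda\to\infty$. If $v\neq0$ and $\mu=\|v\|_{\alpha/2}^{\alpha/(\alpha-1)}$, then
\begin{align}
c_\alpha\int_0^\infty\lambda^{\alpha-3}\cE_v(\lambda\mu)\,d\lambda\le2k_\alpha\mu. \label{eq:energy2}
\end{align}
\end{proposition}
\begin{proof}
Only \eqref{eq:energy} needs a proof. Symmetric decreasing rearrangement satisfies $\int vu\le\int v^*u^*$, $\int u^*=\int u$ and $\cD(u^*)\le\cD(u)$ (\cite[Theorem 3.4 and Lemma 7.17]{LL}). Thus $\cE_v\le\cE_{v^*}$ and we may assume $v=v^*$. Then $\bar v$ is nonincreasing on $(0,\infty)$. By \eqref{eq:layer} and Lemma \ref{lem:average} it suffices to prove
\begin{align}
\cE_v(\lambda)\le\frac12\int_{\R^2}(\bar v(|z|)-\lambda)_+^2\,dz. \label{eq:radial}
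\end{align}

(Step 1) We build a comparison function from semicircles. The Hilbert transform of $\psi_R(x)=\sqrt{(R^2-x^2)_+}$ is $x-\sgn(x)\sqrt{(x^2-R^2)_+}$. Differentiating it gives
\[
\chi_R:=|D|\psi_R=1-\frac{|x|}{\sqrt{x^2-R^2}}\one_{|x|>R},\qquad\|\chi_R\|_1=4R.
\]
Since $\chi_R=1$ on $(-R,R)$, we have $\cD(\psi_R,\psi_{R'})=\frac\pi2\min\{R,R'\}^2$. Let $R(\tau)=|\{s>0\mid\bar v(s)>\tau\}|$. Lemma \ref{lem:average} gives $R(\tau)\lesssim\tau^{-\alpha/2}$, so $R$ is bounded and integrable on $(\lambda,\infty)$. Therefore
\[
\sigma=\int_\lambda^\infty\psi_{R(\tau)}d\tau\in\cC,\qquad w:=|D|\sigma=\int_\lambda^\infty\chi_{R(\tau)}d\tau\in L^1(\R).
\]
For almost every $s>0$ we have $\int_\lambda^\infty\one_{s<R(\tau)}d\tau=(\bar v(s)-\lambda)_+$. Hence
\begin{align}
\cD(\sigma)=\frac12\int_\lambda^\infty\!\!\int_\lambda^\infty\pi\min\{R(\tau),R(\tau')\}^2d\tau d\tau'=\frac12\int_{\R^2}(\bar v(|z|)-\lambda)_+^2dz. \label{eq:sigma}
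\end{align}

(Step 2) We claim that $w\ge v-\lambda$ almost everywhere. For $x>0$,
\[
\int_0^x\chi_R\,dy=x-\sqrt{(x^2-R^2)_+}=\int_0^x\frac{s\one_{s<R}}{\sqrt{x^2-s^2}}ds,
\]
and so
\[
\int_0^xw\,dy=\int_0^x\frac{s(\bar v(s)-\lambda)_+}{\sqrt{x^2-s^2}}ds.
\]
Next, $\bar v(s)=\frac2\pi\int_0^s\frac{v(y)}{\sqrt{s^2-y^2}}dy$ and $\int_y^x\frac{s\,ds}{\sqrt{(x^2-s^2)(s^2-y^2)}}=\frac\pi2$. Fubini's theorem gives
\[
\int_0^x(v-\lambda)\,dy=\int_0^x\frac{s(\bar v(s)-\lambda)}{\sqrt{x^2-s^2}}ds.
\]
Subtracting and rescaling, we find
\[
\int_0^x(w-v+\lambda)\,dy=x\int_0^1\frac{s(\lambda-\bar v(xs))_+}{\sqrt{1-s^2}}ds.
\]
The right hand side is nondecreasing in $x$. As $w$ and $v$ are even, the claim follows.

(Step 3) Let $u\in\cC$. Testing the claim against mollifications of $u$ and passing to the limit, we obtain $\int(v-\lambda)u\le\cD(\sigma,u)$. Thus $J_{v,\lambda}(u)\le2\cD(\sigma,u)-\cD(u)\le\cD(\sigma)$. Together with \eqref{eq:sigma} this proves \eqref{eq:radial}.
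\end{proof}

\subsection{\textbf{Properties of the maximizers}}
Here $v$ need not be symmetric. The truncation arguments below are the usual ones for obstacle problems. They rest on two consequences of the double integral formula for $\cD$. For real $h\in H^{1/2}$ and a nondecreasing Lipschitz function $\Phi$ with $\Phi(0)=0$,
\begin{align}
\cD(h_+,h_-)\le0,\qquad\cD(h,\Phi(h))\ge0. \label{eq:markov}
\end{align}

\begin{lemma}\label{lem:obstacle}
For each $\lambda>0$, $J_{v,\lambda}$ has a unique maximizer $u_\lambda\in\cC$. It has the following properties.
\begin{enumerate}
\item[$(i)$] $\cD(u_\lambda)=\cE_v(\lambda)$.
\item[$(ii)$] For every $\varphi\in\cC$, the number $y_\lambda(\varphi):=\cD(u_\lambda,\varphi)+\lambda\int\varphi$ is at least $\int v\varphi$ and is nondecreasing in $\lambda$.
\item[$(iii)$] The set $\{u_\lambda>0\}$ has finite measure.
\end{enumerate}
\end{lemma}
\begin{proof}
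For $u\in\cC$,
\[
\lambda\|u\|_1+\tfrac12\cD(u)=\tfrac12J_{2v,\lambda}(u)-J_{v,\lambda}(u)\le\tfrac12\cE_{2v}(\lambda)-J_{v,\lambda}(u).
\]
Hence a maximizing sequence is bounded in $L^1\cap H^{1/2}$. A subsequence converges almost everywhere, and weakly in $H^{1/2}$ and in $L^{(\alpha/2)'}$. Its limit is a maximizer by Fatou's lemma and the weak lower semicontinuity of $\cD$. Uniqueness follows from strict concavity.

The variations $u_\lambda\pm\epsilon\varphi$ show that, for $\varphi\in\cC$,
\begin{align}
y_\lambda(\varphi)\ge\int v\varphi,\quad\text{with equality if $\varphi\le Cu_\lambda$ for some $C>0$.} \label{eq:EL}
\end{align}
The choice $\varphi=u_\lambda$ gives $(i)$.

For $(ii)$, let $\lambda<\lambda'$, $h=u_\lambda-u_{\lambda'}$ and
\[
\delta(\varphi):=y_\lambda(\varphi)-y_{\lambda'}(\varphi)=\cD(h,\varphi)-(\lambda'-\lambda)\int\varphi.
\]
Since $h_-\le u_{\lambda'}$, \eqref{eq:EL} gives $\delta(h_-)\ge0$. But $\cD(h,h_-)\le0$ by \eqref{eq:markov}, so $h_-=0$ and $h\in\cC$. Given $\varphi\in\cC$ and $\epsilon>0$, write
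\[
\varphi=\varphi_1+\varphi_2,\qquad\varphi_1=\min\{\varphi,h/\epsilon\}\in\cC,\qquad\varphi_2=(\varphi-h/\epsilon)_+\in\cC.
\]
As $\varphi_1\le u_\lambda/\epsilon$, \eqref{eq:EL} gives $\delta(\varphi_1)\le0$. By \eqref{eq:markov}, $\cD(\varphi-h/\epsilon,\varphi_2)\ge\cD(\varphi_2)$, and therefore
\[
\delta(\varphi_2)\le\cD(h,\varphi_2)\le\epsilon\big(\cD(\varphi,\varphi_2)-\cD(\varphi_2)\big)\le\frac\epsilon4\cD(\varphi).
\]
Letting $\epsilon\to0$ yields $\delta(\varphi)\le0$, which proves $(ii)$.

Finally take $\varphi=\min\{u_\lambda/\epsilon,1\}$. By \eqref{eq:markov}, \eqref{eq:EL} and $0\le\varphi\le1$,
\[
\lambda\int\varphi\le y_\lambda(\varphi)=\int v\varphi\le\|v\|_{\alpha/2}\left(\int\varphi\right)^{1-\frac2\alpha}.
\]
As $\epsilon\to0$ we obtain $|\{u_\lambda>0\}|\le(\|v\|_{\alpha/2}/\lambda)^{\alpha/2}$.
\end{proof}

\section{Sharp trace estimates for tensor products of unitary families}\label{sec:trace}
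\subsection{\textbf{The one-dimensional estimate}}
We begin with Theorem \ref{thm:abstract} for $d=1$. We also record a necessary condition for equality.

\begin{proposition}\label{prop:one}
Let $U$ satisfy \eqref{eq:S}, let $\alpha>2$, and let $0\le V\in Z_{1,\alpha}$ be nonzero. Then $A_V\in\fS^\alpha$ and $\tr A_V^\alpha\le k_\alpha\|V\|_{Z_{1,\alpha}}^\alpha$. If equality holds, there is a nonzero $f\in L^2(\R)$ such that $\{U(t)f\ne0\}$ has finite measure for all $t$ in a set of positive measure.
\end{proposition}
\begin{proof}
Put $\mu(t)=\|V(t)\|_{\alpha/2}^{\alpha/(\alpha-1)}$ and $I_+=\{\mu>0\}$. By homogeneity we may assume $\|V\|_{Z_{1,\alpha}}=1$, that is, $\int_I\mu=1$. Define
\[
e(\lambda)=\int_{I_+}\cE_{V(t)}(\lambda\mu(t))\,dt.
\]
The integrand is measurable, since the supremum defining it may be taken over a countable dense subset of $\cC$. By \eqref{eq:energy2},
\begin{align}
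c_\alpha\int_0^\infty\lambda^{\alpha-3}e(\lambda)\,d\lambda\le2k_\alpha. \label{eq:e}
\end{align}
In particular the nonincreasing function $e$ is finite on $(0,\infty)$.

Let $G\ge0$ have finite rank. Then $\rho_G(t)\in\cC$ for almost every $t$, and $\int\rho_G(t)dx=\tr G$. Condition \eqref{eq:S} gives
\begin{align}
2\iint V\rho_G\,dxdt-2\lambda\tr G-\frac12\tr G^2\le\int_{I_+}J_{V(t),\lambda\mu(t)}(\rho_G(t))\,dt\le e(\lambda). \label{eq:chain}
\end{align}
Taking $G$ to be a rank one projection shows that $A_V$ is bounded. Next let $G=2\lambda P$, where $P\le\one_{(2\lambda,\infty)}(A_V)$ is a finite rank projection. Then \eqref{eq:chain} gives $2\lambda^2\tr P\le e(\lambda)$, so $A_V$ is compact. We may therefore take $G=G_\lambda:=2(A_V-\lambda)_+$. The left hand side of \eqref{eq:chain} is then $2\tr(A_V-\lambda)_+^2$. Now \eqref{eq:layer} and \eqref{eq:e} yield $\tr A_V^\alpha\le k_\alpha$.

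Suppose that equality holds. Then both inequalities in \eqref{eq:chain} are equalities for $G=G_\lambda$ and almost every $\lambda$. Fix such a $\lambda<\|A_V\|$. For almost every $t\in I_+$, $\rho_{G_\lambda}(t)$ maximizes $J_{V(t),\lambda\mu(t)}$. By Lemma \ref{lem:obstacle} $(iii)$ it vanishes outside a set of finite measure. So does $U(t)f$, where $f$ is an eigenfunction of $A_V$ with eigenvalue $\|A_V\|$.
\end{proof}

\subsection{\textbf{A trace inequality for monotone families of matrices}}
The next lemma replaces \eqref{eq:layer} when the threshold is a matrix. No commutativity is assumed.

\begin{lemma}\label{lem:matrix}
Let $\alpha>3$. Let $A\ge0$, $\Lambda\ge0$ and $B_\lambda$ $(\lambda>0)$ be Hermitian matrices of the same size. Suppose that $Y_\lambda:=B_\lambda+\lambda\Lambda$ is nondecreasing in $\lambda$, that $Y_\lambda\ge A$, and that $B_\lambda\to0$ as $\lambda\to\infty$. Then
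\begin{align}
\tr A^\alpha\le c_\alpha\int_0^\infty\lambda^{\alpha-3}\tr\big(\Lambda^{\alpha-2}B_\lambda^2\big)\,d\lambda. \label{eq:matrix}
\end{align}
\end{lemma}
\begin{proof}
(Step 1) Fix $s>0$ and define, by the functional calculus of $\Lambda$,
\[
M_\lambda=\max\{\lambda\Lambda,s\},\qquad\Pi_\lambda=\one_{(s,\infty)}(\lambda\Lambda).
\]
Then $M_{\lambda'}-M_\lambda=\int_\lambda^{\lambda'}\Lambda\Pi_\tau d\tau$. We prove
\begin{align}
\tr(A-s)_+^3\le3\int_0^\infty\tr\big(\Lambda\Pi_\lambda B_\lambda^2\big)\,d\lambda. \label{eq:cubic}
\end{align}
On Hermitian matrices, $X\mapsto\tr X_+^3$ is nondecreasing and convex, with gradient $3X_+^2$. Put $f(\lambda)=\tr(Y_\lambda-M_\lambda)_+^3$. For $\lambda<\lambda'$ we use in turn the monotonicity of $Y$, convexity, and $X_+^2\le X^2$:
\begin{align*}
f(\lambda)-f(\lambda')&\le\tr(Y_\lambda-M_\lambda)_+^3-\tr(Y_\lambda-M_{\lambda'})_+^3\\
&\le3\tr\big[(Y_\lambda-M_\lambda)_+^2(M_{\lambda'}-M_\lambda)\big]\\
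&\le3\int_\lambda^{\lambda'}\tr\big[(Y_\lambda-M_\lambda)^2\Lambda\Pi_\tau\big]d\tau.
\end{align*}
We sum this over a partition of $[\epsilon,L]\subset(0,\infty)$ and let the mesh tend to zero. The monotone family $Y$ is bounded on $[\epsilon,L]$ and continuous outside a countable set. Dominated convergence therefore gives
\[
f(\epsilon)-f(L)\le3\int_\epsilon^L\tr\big[(Y_\lambda-M_\lambda)^2\Lambda\Pi_\lambda\big]d\lambda.
\]
Since $M_\lambda\Pi_\lambda=\lambda\Lambda\Pi_\lambda$, the integrand equals
\[
\big\|(Y_\lambda-M_\lambda)\Pi_\lambda\Lambda^{1/2}\big\|_{\fS^2}^2=\big\|B_\lambda\Pi_\lambda\Lambda^{1/2}\big\|_{\fS^2}^2=\tr\big(\Lambda\Pi_\lambda B_\lambda^2\big).
\]
For small $\epsilon$ we have $M_\epsilon=s$, so $f(\epsilon)\ge\tr(A-s)_+^3$. Moreover $M_L\ge L\Lambda$, so $f(L)\le\tr(B_L)_+^3\to0$ as $L\to\infty$. This proves \eqref{eq:cubic}.

(Step 2) We multiply \eqref{eq:cubic} by $s^{\alpha-4}$ and integrate over $s>0$. As $\alpha>3$,
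\[
\int_0^\infty s^{\alpha-4}\tr(A-s)_+^3\,ds=\frac{3\tr A^\alpha}{c_\alpha(\alpha-3)},\qquad\int_0^\infty s^{\alpha-4}\one_{(s,\infty)}(\lambda\Lambda)\,ds=\frac{(\lambda\Lambda)^{\alpha-3}}{\alpha-3}.
\]
These identities give \eqref{eq:matrix}.
\end{proof}

\subsection{\textbf{Operator-valued estimate and induction on the dimension}}
We now extend Proposition \ref{prop:one} to operator-valued potentials, with the same constant.

\begin{proposition}\label{prop:lift}
Let $U$ satisfy \eqref{eq:S}, let $\alpha>3$, and let $\cK$ be a separable Hilbert space. Let $v_1,\dots,v_N\in L^{\alpha/2}(\R)\cap L^\infty(\R)$ be nonnegative and nonzero, and put $\mu_i=\|v_i\|_{\alpha/2}^{\alpha/(\alpha-1)}$. For each $t\in I$ let $P_1(t),\dots,P_N(t)$ be mutually orthogonal projections on $\cK$. Assume that they are weakly measurable in $t$ and vanish outside a bounded interval. Define
\[
A=\sum_i\int_IU(t)^*v_iU(t)\otimes P_i(t)\,dt,\qquad\Lambda=\sum_i\mu_i\int_IP_i(t)\,dt.
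\]
Then
\[
\tr_{L^2(\R)\otimes\cK}A^\alpha\le k_\alpha\tr_\cK\Lambda^{\alpha-1}.
\]
\end{proposition}
\begin{proof}
Let $\cH_0\subset L^2(\R)$ and $\cK_0\subset\cK$ be finite dimensional subspaces. Let $A_0$ and $\Lambda_0$ be the compressions of $A$ and $\Lambda$ to $\cH_0\otimes\cK_0$ and $\cK_0$. By \eqref{eq:variational} it suffices to show $\tr A_0^\alpha\le k_\alpha\tr\Lambda_0^{\alpha-1}$ and to let the subspaces exhaust $L^2(\R)$ and $\cK$. We choose orthonormal bases $\{f_m\}$ of $\cH_0$ and $\{e_n\}$ of $\cK_0$ with $\Lambda_0e_n=l_ne_n$.

(Step 1) Let $u_{i,\lambda}$ be the maximizer of $J_{v_i,\lambda\mu_i}$, and let $g_{mm'}(t)=U(t)f_m\,\overline{U(t)f_{m'}}$. We define $B_\lambda$ on $\cH_0\otimes\cK_0$ by
\begin{align}
\langle B_\lambda(f_m\otimes e_n),f_{m'}\otimes e_{n'}\rangle=\sum_i\int_I\langle P_i(t)e_n,e_{n'}\rangle\,\cD(g_{mm'}(t),u_{i,\lambda})\,dt. \label{eq:B}
\end{align}
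The integrals converge by \eqref{eq:S}. For $\Psi=\sum a_{mn}f_m\otimes e_n$ put
\[
\varphi_i(t,x)=\Big\|\sum_{m,n}a_{mn}\,(U(t)f_m)(x)\,P_i(t)e_n\Big\|_\cK^2.
\]
This function is nonnegative and is a linear combination of the $g_{mm'}(t)$. Thus $\varphi_i(t)\in\cC$ for almost every $t$. By unitarity, $\int\varphi_i(t)dx=\langle(1\otimes P_i(t))\Psi,\Psi\rangle$. Consequently
\begin{align*}
\langle A_0\Psi,\Psi\rangle&=\sum_i\int_I\int_\R v_i\varphi_i(t)\,dxdt,\\
\langle(B_\lambda+\lambda\,1\otimes\Lambda_0)\Psi,\Psi\rangle&=\sum_i\int_I\left(\cD(u_{i,\lambda},\varphi_i(t))+\lambda\mu_i\int_\R\varphi_i(t)\,dx\right)dt.
\end{align*}
In particular $B_\lambda$ is Hermitian. By Lemma \ref{lem:obstacle} $(ii)$, $B_\lambda+\lambda\,1\otimes\Lambda_0$ is nondecreasing in $\lambda$ and is bounded below by $A_0$.

(Step 2) We prove that, for each $n$,
\begin{align}
\sum_m\|B_\lambda(f_m\otimes e_n)\|^2\le\frac12\sum_i\cE_{v_i}(\lambda\mu_i)\int_I\|P_i(t)e_n\|^2dt. \label{eq:column}
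\end{align}
Fix $n'$ as well, and denote the entry \eqref{eq:B} by $b_{mm'}$. Then
\[
b_{mm'}=\int_I\cD(g_{mm'}(t),w_{n'}(t))\,dt,\qquad w_{n'}(t)=\sum_i\langle e_{n'},P_i(t)e_n\rangle u_{i,\lambda}.
\]
Let $G=\sum_{m,m'}\overline{b_{mm'}}\langle\cdot,f_{m'}\rangle f_m$. The Cauchy--Schwarz inequality and \eqref{eq:S} give
\[
\sum_{m,m'}|b_{mm'}|^2=\int_I\cD(\rho_G(t),w_{n'}(t))\,dt\le\Big(\frac12\sum_{m,m'}|b_{mm'}|^2\Big)^{1/2}\Big(\int_I\cD(w_{n'}(t))\,dt\Big)^{1/2}.
\]
Hence $\sum_{m,m'}|b_{mm'}|^2\le\frac12\int_I\cD(w_{n'}(t))dt$. By Bessel's inequality and the orthogonality of the $P_i(t)$,
\[
\sum_{n'}|\hat w_{n'}(t,\xi)|^2\le\Big\|\sum_i\overline{\hat u_{i,\lambda}(\xi)}P_i(t)e_n\Big\|^2=\sum_i|\hat u_{i,\lambda}(\xi)|^2\|P_i(t)e_n\|^2.
\]
We multiply by $\frac{|\xi|}{2\pi}$ and integrate in $\xi$ and $t$. Lemma \ref{lem:obstacle} $(i)$ then yields \eqref{eq:column}.

(Step 3) By \eqref{eq:column}, $B_\lambda\to0$ as $\lambda\to\infty$. Thus Lemma \ref{lem:matrix} applies to $A_0$, $1\otimes\Lambda_0$ and $B_\lambda$. Using \eqref{eq:column} and \eqref{eq:energy2}, we obtain
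\begin{align*}
\tr A_0^\alpha&\le\sum_nl_n^{\alpha-2}\,c_\alpha\int_0^\infty\lambda^{\alpha-3}\sum_m\|B_\lambda(f_m\otimes e_n)\|^2d\lambda\\
&\le k_\alpha\sum_nl_n^{\alpha-2}\sum_i\mu_i\int_I\|P_i(t)e_n\|^2dt=k_\alpha\sum_nl_n^{\alpha-1}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
The case $d=1$ is Proposition \ref{prop:one}. Let $d\ge2$ and assume the theorem in dimension $d-1$. Note that $\alpha>d+1\ge3$. Write $x=(x_1,x')$ and $U'=U_2\otimes\cdots\otimes U_d$. For $V\ge0$ set
\[
\widetilde V(t,x')=\left(\int_\R V(t,x_1,x')^{\frac\alpha2}dx_1\right)^{\frac2{\alpha-1}},\qquad A'_{\widetilde V}=\int_IU'(t)^*\widetilde V(t,\cdot)U'(t)\,dt.
\]
Then
\begin{align}
\|\widetilde V\|_{Z_{d-1,\alpha-1}}^{\alpha-1}=\left(\int_I\Big(\int_{\R^d}V^{\frac\alpha2}dx\Big)^{\frac2{\alpha-d}}dt\right)^{\alpha-d}=\|V\|_{Z_{d,\alpha}}^\alpha. \label{eq:norms}
\end{align}
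Since $K_{d,\alpha}=k_\alpha K_{d-1,\alpha-1}$, it suffices to show that $A_V$ is bounded and
\begin{align}
\tr A_V^\alpha\le k_\alpha\tr(A'_{\widetilde V})^{\alpha-1}. \label{eq:step}
\end{align}

First let $V\ge0$ be a step function, that is, a finite linear combination of indicator functions of bounded boxes. Then $V=\sum_iv_i(x_1)\one_{E_i}(t,x')$ with disjoint bounded sets $E_i$. In this case \eqref{eq:step} is Proposition \ref{prop:lift} for $U_1$, with $\cK=L^2(\R^{d-1})$ and $P_i(t)=U'(t)^*\one_{E_i}(t,\cdot)U'(t)$.

In general, choose step functions $V_n\ge0$ converging to $V$ in $Z_{d,\alpha}$ and almost everywhere. By the triangle and H\"older inequalities, $\widetilde V_n\to\widetilde V$ in $Z_{d-1,\alpha-1}$. The induction hypothesis, applied to $(\widetilde V_n-\widetilde V)_\pm$, shows that $A'_{\widetilde V_n}\to A'_{\widetilde V}$ in $\fS^{\alpha-1}$. For a finite orthonormal system $\{f_j\}$, Fatou's lemma and \eqref{eq:variational} now give
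\[
\sum_j\left(\iint V|U(t)f_j|^2dxdt\right)^\alpha\le\liminf_{n\to\infty}\tr A_{V_n}^\alpha\le k_\alpha\tr(A'_{\widetilde V})^{\alpha-1}.
\]
Hence $A_V$ is bounded, and \eqref{eq:step} follows from \eqref{eq:variational}.
\end{proof}

\section{The best constant for quadratic Hamiltonians}\label{sec:quadratic}
Let $H$ and $I$ be as in Theorem \ref{thm:main}. After a rotation and the subtraction of a constant,
\[
H=\sum_{j=1}^dh_j,\qquad h_j=D_j^2+\kappa_jx_j^2+E_jx_j,
\]
with real $E_j$ and $\kappa_j\le\kappa$. Thus $e^{-itH}$ is the tensor product of the groups $U_j(t)=e^{-ith_j}$. The Heisenberg equations are linear, and they give
\begin{align}
X_j(t):=U_j(t)^*x_jU_j(t)=a_j(t)x_j+b_j(t)D_j+\gamma_j(t). \label{eq:heisenberg}
\end{align}
Here $\gamma_j$ is a smooth real function with $\gamma_j(0)=0$, and
\[
a_j(t)=\cos(2\sqrt{\kappa_j}\,t),\qquad b_j(t)=\frac{\sin(2\sqrt{\kappa_j}\,t)}{\sqrt{\kappa_j}}.
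\]
These are hyperbolic functions if $\kappa_j<0$, and $(a_j,b_j)=(1,2t)$ if $\kappa_j=0$. The assumption on $I$ ensures that
\begin{align}
a_jb_j'-a_j'b_j=2,\qquad a_j(s)b_j(t)-a_j(t)b_j(s)=b_j(t-s)\ne0\quad(s,t\in I,\ s\ne t). \label{eq:wronskian}
\end{align}

\subsection{\textbf{The strict upper bound}}
\begin{lemma}\label{lem:quadratic}
Each $U_j$ satisfies \eqref{eq:S} on $I$. Moreover, let $s,t\in I$ be distinct and $f\in L^2(\R)$. If both $\{U_j(s)f\ne0\}$ and $\{U_j(t)f\ne0\}$ have finite measure, then $f=0$.
\end{lemma}
\begin{proof}
We drop the index $j$. For a finite rank operator with kernel $G(x,y)$, put
\[
\Theta(\zeta)=\tr\big(Ge^{-i(\zeta_1x+\zeta_2D)}\big)=\int_\R G\big(x-\tfrac{\zeta_2}2,x+\tfrac{\zeta_2}2\big)e^{-i\zeta_1x}dx.
\]
Plancherel's theorem gives $\int_{\R^2}|\Theta|^2d\zeta=2\pi\|G\|_{\fS^2}^2$. By \eqref{eq:heisenberg}, $|\hat\rho_G(t,\xi)|=|\Theta(\xi a(t),\xi b(t))|$. By \eqref{eq:wronskian}, the map $(t,\xi)\mapsto\xi(a(t),b(t))$ is injective on $I\times(\R\setminus\{0\})$ and has Jacobian $2|\xi|$. Therefore
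\[
\int_I\cD(\rho_G(t))\,dt\le\frac1{4\pi}\int_{\R^2}|\Theta|^2d\zeta=\frac12\|G\|_{\fS^2}^2.
\]

For the second assertion, note that $|U(t)f|^2dx$ is the spectral measure of $X(t)$ in the state $f$. By \eqref{eq:wronskian}, a metaplectic operator composed with a phase space translation transforms the pair $(X(s),X(t))$ into $(x,b(t-s)D)$. It maps $f$ to a function $g$ such that both $g$ and $\hat g$ vanish outside sets of finite measure. Such a function is zero by Benedicks' theorem \cite{Be}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
By Lemma \ref{lem:quadratic}, Theorem \ref{thm:abstract} applies to $U(t)=e^{-itH}$. Let $0\le V\in Z_{d,\alpha}$ have norm one. We use \eqref{eq:step} and \eqref{eq:norms} $d-1$ times, and then Proposition \ref{prop:one}. Lemma \ref{lem:quadratic} excludes equality in the last step. Hence $\tr A_V^\alpha<K_{d,\alpha}$.

Let $\rho=\sum_j|\nu_j||e^{-itH}f_j|^2$. By H\"older's inequality and \eqref{eq:variational},
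\[
\iint V\rho\,dxdt=\sum_j|\nu_j|\langle A_Vf_j,f_j\rangle\le\|\nu\|_{\ell^\beta}(\tr A_V^\alpha)^{1/\alpha}<K_{d,\alpha}^{1/\alpha}\|\nu\|_{\ell^\beta}.
\]
By duality $\rho\in L^{q/2}(I;L^{r/2}_x)$. Both exponents lie in $(1,\infty)$, so the norm of $\rho$ equals $\iint V\rho$ for some $V\ge0$ of norm one. This proves \eqref{eq:main}.
\end{proof}

\subsection{\textbf{The semiclassical limit}}
It remains to bound the constant from below. For $V\ge0$ on $\R\times\R^d$ we write
\[
\mathcal XV(y,\eta)=\int_\R V(s,y+s\eta)\,ds,
\]
and in this subsection $\|V\|$ denotes the norm of $Z_{d,\alpha}$ over the whole time axis.

\begin{lemma}\label{lem:limit}
If \eqref{eq:ons} holds on $I$ with a constant $C$, then
\begin{align}
(4\pi)^{-d}\iint_{\R^{2d}}(\mathcal XV)^\alpha\,dyd\eta\le C^\alpha\|V\|^\alpha\quad\text{for all }V\ge0. \label{eq:xray}
\end{align}
\end{lemma}
\begin{proof}
Since $e^{-itH}$ is a group, we may translate $I$ so that $0\in I$. By density and Fatou's lemma we may assume that $V$ is continuous and compactly supported. For small $\epsilon>0$, the function $V_\epsilon(t,x)=\epsilon^{-1}V(t/\epsilon,x)$ is supported in $I\times\R^d$. Testing \eqref{eq:ons} against it and using \eqref{eq:variational}, we obtain
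\[
\tr A_{V_\epsilon}^\alpha\le C^\alpha\|V_\epsilon\|^\alpha=C^\alpha\epsilon^{-d}\|V\|^\alpha.
\]
The coherent states
\[
\phi_{y,\eta}(x)=(\pi\epsilon)^{-d/4}\exp\left(\frac{-|x-y|^2+i\eta\cdot x}{2\epsilon}\right)
\]
resolve the identity with respect to $(4\pi\epsilon)^{-d}dyd\eta$. Jensen's inequality therefore gives
\[
(4\pi)^{-d}\iint\langle A_{V_\epsilon}\phi_{y,\eta},\phi_{y,\eta}\rangle^\alpha dyd\eta\le\epsilon^d\tr A_{V_\epsilon}^\alpha\le C^\alpha\|V\|^\alpha.
\]
Consider the probability density $|e^{-i\epsilon sH}\phi_{y,\eta}|^2$. By \eqref{eq:heisenberg}, the mean and the variance of its $j$-th coordinate satisfy
\[
a_j(\epsilon s)y_j+\frac{b_j(\epsilon s)}{2\epsilon}\eta_j+\gamma_j(\epsilon s)\to y_j+s\eta_j,\qquad\frac{\epsilon\,a_j(\epsilon s)^2}2+\frac{b_j(\epsilon s)^2}{2\epsilon}\to0
\]
as $\epsilon\to0$. Hence $\langle A_{V_\epsilon}\phi_{y,\eta},\phi_{y,\eta}\rangle\to\mathcal XV(y,\eta)$, and Fatou's lemma proves \eqref{eq:xray}.
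\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
We evaluate \eqref{eq:xray} at $V(t,x)=(1+t^2+|x|^2)^{-1}$. For $p>d$ let
\[
L_p=\int_{\R^d}(1+|x|^2)^{-p/2}dx=\pi^{d/2}\,\frac{\Gamma(\frac{p-d}2)}{\Gamma(\frac p2)}.
\]
Since $\int V^{\alpha/2}dx=L_\alpha(1+t^2)^{-(\alpha-d)/2}$, we have $\|V\|^\alpha=\pi^{\alpha-d}L_\alpha^2$. Split $y$ into its components $y_\parallel$ and $y_\perp$ parallel and orthogonal to $\eta$. Integration in $s$ gives
\[
\mathcal XV(y,\eta)=\pi\Big((1+|\eta|^2)(1+|y_\perp|^2)+|y_\parallel|^2\Big)^{-1/2}.
\]
Rescaling $y_\parallel$, we find $\int(\mathcal XV)^\alpha dy=\pi^\alpha L_\alpha(1+|\eta|^2)^{-(\alpha-1)/2}$. Thus $\iint(\mathcal XV)^\alpha dyd\eta=\pi^\alpha L_\alpha L_{\alpha-1}$, and
\begin{align}
\frac{(4\pi)^{-d}\iint(\mathcal XV)^\alpha dyd\eta}{\|V\|^\alpha}=\frac{L_{\alpha-1}}{4^dL_\alpha}=K_{d,\alpha}. \label{eq:value}
\end{align}
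By Lemma \ref{lem:limit}, every constant $C$ for which \eqref{eq:ons} holds satisfies $C^\alpha\ge K_{d,\alpha}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kinetic}]
By duality and the substitution $\eta=2\xi$, the kinetic inequality with constant $C$ is equivalent to \eqref{eq:xray}. It holds with $C^\alpha=K_{d,\alpha}$ by \eqref{eq:main} and Lemma \ref{lem:limit}. By \eqref{eq:value} it fails for every smaller constant.
\end{proof}

\subsection{\textbf{Applications to other operators}}
\begin{example}
Let $d\ge2$, $B\ne0$, and consider the constant magnetic field Hamiltonian
\[
H_B=\left(D_1+\tfrac B2x_2\right)^2+\left(D_2-\tfrac B2x_1\right)^2+\sum_{j\ge3}D_j^2.
\]
It is the sum of $-\Delta+\frac{B^2}4(x_1^2+x_2^2)$ and a generator of rotations which commutes with this operator. Rotations do not change the $L^{r/2}_x$ norm of a density. Hence Theorem \ref{thm:main}, including strictness and optimality, holds for $H_B$ on every nonempty open interval of length at most $\pi/|B|$.
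\end{example}

\begin{example}
Let $p\in C^2(\R;\R)$ satisfy $|p''|\ge2$, and let $U(t)=e^{-itp(D)}$. If $\widetilde G$ is the kernel of $G$ in the unitary Fourier representation, then
\[
\hat\rho_G(t,\xi)=\int_\R\widetilde G(\eta+\xi,\eta)\,e^{-it(p(\eta+\xi)-p(\eta))}d\eta.
\]
Since $|p'(\eta+\xi)-p'(\eta)|\ge2|\xi|$, Plancherel's theorem in $t$ gives
\[
\int_\R|\hat\rho_G(t,\xi)|^2dt\le\frac\pi{|\xi|}\int_\R|\widetilde G(\eta+\xi,\eta)|^2d\eta.
\]
Thus \eqref{eq:S} holds on $\R$. By Theorem \ref{thm:abstract} and duality, \eqref{eq:ons} holds on $\R$ with $C=K_{d,\alpha}^{1/\alpha}$ for $H=\sum_jp_j(D_j)$ whenever $|p_j''|\ge2$ for all $j$. This includes the non-elliptic operators $\sum_j\pm D_j^2$. For these the constant is again optimal: in the proof of Lemma \ref{lem:limit} only the signs of the corresponding $\eta_j$ change.
\end{example}

\end{document}
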